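\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Brownian Hard Balls in Narrow Tubes:\\ from Single-File to Normal Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Brownian hard balls of diameter $1$ in a $d$-dimensional tube of diameter $2+\delta$, in equilibrium at an arbitrary pressure. The balls can overtake each other only if $\delta>0$. We prove that, uniformly across this threshold, a tagged ball behaves at large times like the sum of a fractional Brownian motion of index $1/4$ and an independent Wiener process, and we compute both coefficients. The overtaking rate and the self-diffusion constant are asymptotic to explicit multiples of $\delta^{(d+1)/2}$. For discs this decides between the disputed exponents $3/2$ and $2$ of the hopping time. In every dimension it shows that the Mon--Percus relation between hopping time and diffusion constant fails at the threshold.
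\end{abstract}

\section{Introduction}

Let $d\ge2$ and $-1<\delta\le 1/10$, and let $K=K_\delta\subset\R^{d-1}$ be the open ball of diameter $1+\delta$ centred at $0$. We place $N$ hard balls of diameter $1$ in the tube of diameter $2+\delta$ around the $x$-axis, so that their centres lie in $\R\times K$, and we repeat the configuration with period $L$. If $\mathbf e$ is the unit vector of the axis, the state space is
\[
O_L=\{z\in(\R\times K)^N:\ |z^i-z^j-kL\mathbf e|>1\text{ for all }k\in\Z,\ (j,k)\ne(i,0)\}.
\]
Two balls can overtake each other exactly when $\delta>0$.

Let $Z_t$ be the Wiener process in $O_L$ with normal reflection. Formally,
\[
dZ^i_t=dW^i_t+\mathbf n(Z^i_t)\,dl^i_t+\sum_{j,k}(Z^i_t-Z^j_t-kL\mathbf e)\,dl^{ijk}_t,
\]
where the $W^i$ are independent Wiener processes, $\mathbf n$ is the inward normal of the wall, and $l^i,l^{ijk}$ are the local times of collisions. Since $O_L$ is not smooth, we define $Z$ by the Dirichlet form $\frac12\int|\nabla u|^2$ on $H^1(O_L)$; see \cite{Ch,FOT}. The first ball is \emph{tagged}, and $X_t$ is its axial coordinate.

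We list the centres and their periodic images in axial order as $(x_j,y_j)_{j\in\Z}$. Put $\eta_j=x_{j+1}-x_j$ and $\omega=(y_j,\eta_j)_{j\in\Z/N}$. The equilibrium law at pressure $p>0$ is
\begin{equation}\label{mu}
\mu_N(d\omega)=\Xi_N^{-1}e^{-pL}\,1_{\{\omega\text{ admissible}\}}\prod_j dy_j\,d\eta_j,\qquad L=\sum_{j=0}^{N-1}\eta_j ,
\end{equation}
where admissible means that no two balls overlap. We draw $\omega$ from $\mu_N$, put $x_0=0$, and start from $Z_0^{j+1}=(x_j,y_j)$, $0\le j<N$. The period $L$ is then constant in time. At later times the list is numbered so that each $x_j(t)$ is continuous. The \emph{rank} $n_t$ is the index of the tagged ball, so $X_t=x_{n_t}(t)$ and $n_0=0$.

The problem is to find the effective one-dimensional motion of $X_t$. For a single particle in a narrow tube, the limit is a diffusion with gluing conditions. This was shown for branching tubes in \cite{FW}, and for asymptotically non-smooth tubes by Spiliopoulos \cite{Sp}, whose paper is our starting point. There the scale function is the Fick--Jacobs integral $\int dx/V(x)$, where $V$ is the volume of the cross-section. In a pore filled with particles the narrow non-smooth tubes lie in the configuration space. The set $O_L$ consists of one room for each ordering of the balls, and the rooms are joined by passages that close as $\delta\downarrow0$.

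For $\delta\le0$ the mean square displacement is expected to grow like $t^{1/2}$, with a coefficient predicted by Kollmann \cite{Ko}; see also \cite{BG}. Theorems of this kind are known for particles on a line \cite{Ha,Ar,PS}, while hard balls in the whole space diffuse normally \cite{Os}. The crossover at $\delta=0$ has been studied by approximations and simulations, which have left two disagreements.

The first concerns the time $T_{\rm hop}$ needed to overtake a neighbour. For discs, transition state theory gives $T_{\rm hop}\asymp\delta^{-2}$ and the Fick--Jacobs reduction gives $\delta^{-3/2}$ \cite{BMP,KP}. The computations in \cite{MP06,Mo09} favour the first exponent, and the disagreement is described as unresolved in \cite{Mo14,WSB}. The second concerns the self-diffusion constant $D$. Mon and Percus \cite{MP} proposed that $D\asymp T_{\rm hop}^{-1/2}$, and this relation is used in \cite{SPL,WSB}. In descriptions with a prescribed overtaking rate, $D$ is instead proportional to that rate when the rate is small \cite{HK,OGO}. This is rigorous for point particles that exchange labels \cite{Gr}; see also \cite{Cr} on overtaking in one dimension. We know of no earlier theorem on the crossover for balls in a tube.

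Our result is expressed through the following constants. As $N\to\infty$, the law $\mu_N$ converges locally to a stationary law $\mu^\delta$ (Lemma \ref{Lstat}).
\begin{enumerate}
\item Fix $\delta_*\in(-1,0]$. The mean spacing and the compressibility are
\[
a=\E\eta_0,\qquad \chi=\sum_{j\in\Z}\Cov(\eta_0,\eta_j),\qquad\text{both under }\mu^{\delta_*}.
\]
\item Call a point vacant if its distance from every centre exceeds $1$. Let $V_1$ be the volume of the vacant part of $(x_0,x_1)\times K$. Let $V_2$ be the measure of the set of $(x,e)\in(x_0,x_1)\times\mathbb S^{d-2}$ for which both points $(x,\pm e/2)$ are vacant; $\mathbb S^0$ carries counting measure. The density of pairs lying side by side is
\[
g=\E V_2/(\E V_1)^2\in(0,\infty),\qquad\text{under }\mu^0 .
\]
\item Put $\Phi(\xi)=(1+2\xi^2)^2(1+\xi^2)^{(d-2)/2}$ and
\[
J=\int_\R\frac{d\xi}{\Phi(\xi)},\qquad I=\int_{v\in\R^{d-2},\ |v|^2<1/2}\frac{(1-2|v|^2)^2}{\sqrt{1-|v|^2}}\,dv,\qquad c_d=\frac I{4J},
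\]
with $I=1$ for $d=2$. In particular $c_2=1/(\pi\sqrt2)$ and $c_3=\pi/16$. Finally,
\[
\nu=c_d\,g\,\max(\delta,0)^{(d+1)/2}.
\]
\end{enumerate}

\begin{thm}\label{main}
Fix $d\ge2$, $p>0$ and $\delta_*\in(-1,0]$. Let $\delta\to\delta_*$, $T\to\infty$ and $N/\sqrt T\to\infty$, with no other relation between these parameters. Put
\[
\Sigma^2=\sqrt{2\chi T/\pi}+2a^2\nu T .
\]
Then $\E X_T^2/\Sigma^2\to1$. If moreover $2a^2\nu T/\Sigma^2\to\alpha\in[0,1]$, then
\[
\Sigma^{-1}X_{Tt}\longrightarrow\sqrt{1-\alpha}\,B^{1/4}_t+\sqrt\alpha\,B_t\quad\text{weakly in }C[0,1].
\]
Here $B^{1/4}$ is a standard fractional Brownian motion of Hurst index $1/4$, and $B$ is an independent standard Wiener process.
\end{thm}

For fixed $\delta\le0$ this proves Kollmann's formula for hard balls at every pressure. For fixed $\delta>0$, let $\underline D(\delta)$ and $\overline D(\delta)$ be the lower and upper limits of $\E X_T^2/(2T)$ as $T\to\infty$ and $N/\sqrt T\to\infty$. Applying the theorem with $\delta_*=0$ along diagonal sequences gives the following.

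\begin{cor}\label{cor}
As $\delta\downarrow0$, both $\underline D(\delta)$ and $\overline D(\delta)$ are asymptotic to $c_d\,g\,a^2\delta^{(d+1)/2}$.
\end{cor}

The next theorem identifies $\nu$ as the overtaking rate. Let $T_{\rm hop}$ be the first time at which the tagged ball has the same axial coordinate as another ball.

\begin{thm}\label{hop}
Let $\delta\downarrow0$ and $N\to\infty$. The finite-dimensional distributions of $n_{t/\nu}$ converge to those of the random walk on $\Z$ that jumps to each neighbour at rate $1$. The laws of $\nu T_{\rm hop}$ are tight in $(0,\infty)$.
\end{thm}

The hopping exponent for discs is therefore $3/2$. In every dimension the diffusion constant has order $T_{\rm hop}^{-1}$, not $T_{\rm hop}^{-1/2}$. Single-file behaviour persists up to times of order $T_{\rm hop}^2$, by which time the tagged ball has changed rank many times.

\begin{rem}
All statements concern the continuous dynamics started in equilibrium. The condition $N\gg\sqrt T$ makes the motion of the centre of mass negligible. We do not prove that $\underline D(\delta)=\overline D(\delta)$ for a fixed $\delta>0$.
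\end{rem}

As an example, compare $\nu$ with what the scale function of \cite{Sp} would predict. At axial separation $s$, the passage for two balls has a cross-section of volume
\[
V(s)=|\{(y,y')\in K^2:|y-y'|^2>1-s^2\}|\asymp(\delta+s^2/2)^{(d+2)/2}.
\]
The Fick--Jacobs value of the rate is $g\big(|\mathbb S^{d-2}|\int ds/V(s)\big)^{-1}$. For $d=2$ it is asymptotic to $\nu$. For $d=3$ it has the right exponent, but gives the constant $1/5$ in place of $\pi/16$. The reason is that for $d\ge3$ the passage is as wide as it is long in $d-2$ directions.

Section 2 deduces both theorems from five lemmas. Section 3 treats the equilibrium law and a martingale approximation. Section 4 shows that the ordered file follows a stochastic heat equation; it uses only the connectedness of the ordered configurations and needs no spectral gap. Section 5 computes the conductance of a passage, and shows that the other balls add no resistance at leading order, however dense they are.

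\section{Proof of the Main Theorem}

Limits are taken along a sequence of parameters, and estimates are claimed for all sufficiently late terms. Constants $C$ may depend on $d,p,\delta_*$ and on fixed test functions; subscripts show further dependence. We write $\|\cdot\|_q$ for the $L^q$ norm, $\|\cdot\|=\|\cdot\|_2$, and $a_N=\E_{\mu_N}\eta_0$. The pair $\omega_j=(y_j,\eta_j)$ is a \emph{site}, an \emph{arc} is a set of consecutive sites, and $(S\omega)_j=\omega_{j+1}$.

Our numbering is the one for which $x_0+\dots+x_{N-1}$ equals the sum of the axial coordinates of $Z^1,\dots,Z^N$. So $x_j$, $\omega$ and $n$ are functions of $Z$, and $\nabla x_0,\dots,\nabla x_{N-1}$ are orthonormal almost everywhere. We use three \emph{environments}:
\[
\omega,\qquad \hat\omega=S^n\omega,\qquad(\hat\omega,\ n\bmod Q)\quad\text{for a fixed integer }Q.
\]
Each is the quotient of $O_L$ by a group of isometries that contains the common axial translations. For $\omega$, the group also contains all permutations of the balls, and the shifts of individual balls by multiples of $L$ with sum zero. For $\hat\omega$, it contains the permutations of the untagged balls and all shifts by multiples of $L$. The third group has finite index in the second.

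Each environment is therefore a stationary reversible process. The first two have law $\mu_N$. The third has law $\mu_N\otimes\text{uniform}$, once an independent uniform constant is added to $n$. We put
\[
\cE(f,u)=\tfrac12\E[\nabla f\cdot\nabla u],\qquad\cE(u)=\cE(u,u),\qquad M^f_t=\int_0^t\nabla f(Z_s)\cdot dW_s ,
\]
with gradients taken in $z$ for fixed $L$. A \emph{test function} $u$ is a weakly differentiable function of the environment under discussion with $\|u\|^2+\cE(u)<\infty$. Terms $o(1)$ are uniform in $u$.

\begin{lem}\label{Lstat}
There are $k_0$, $\theta<1$ and stationary laws $\mu^\delta$, whose finite marginals are continuous in $\delta$ in total variation, such that the following holds under $\mu_N$.

(a) Given all other variables, $\eta_j$ is a number in $[0,1]$ plus an exponential variable of rate $p$.

(b) Let $k\ge k_0$. Given the sites at distance more than $k$ from an arc, assuming there are any, the law of the arc has density $1+O(\theta^k)$ with respect to $\mu^\delta$.

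(c) If $f,f'$ depend on arcs at distance more than $k_0$, then $\|ff'\|\le C\|f\|\|f'\|$. If the $f_b$ depend on disjoint arcs, then $\Var\sum f_b\le C\sum\Var f_b$.

(d) We have $a_N\to a$, $\chi>0$, and $\|x_j-x_0-a_Nj\|_q\le C_q|j|^{1/2}$ for $|j|\le N$. If $1\ll\ell\ll N$, then $\ell^{-1/2}(x_j-x_0-a_Nj)$, with $j=\lfloor\ell s\rfloor$, converges to $\sqrt\chi$ times a two-sided Wiener process in $s$.
\end{lem}

\begin{lem}\label{Lmart}
Fix an environment. Let $f$ be a function of $Z$ with bounded gradient, which changes only by additive constants under the corresponding group. Let $t\le T$.

(a) $f(Z_t)-f(Z_0)=\frac12(M^f_t+\hat M_{T-t}-\hat M_T)$, where $\hat M$ has the law of $M^f$.

(b) Let $G\in L^2$ be a function of the environment. Suppose that
\[
|\cE(f,u)+\E[Gu]|\le\varepsilon\big(\cE(u)+\|u\|^2/T\big)^{1/2}
\]
for all test functions $u$. Then
\[
\Big\|f(Z_t)-f(Z_0)-\int_0^tG(Z_s)\,ds-M^f_t\Big\|\le5\varepsilon\sqrt T .
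\]
\end{lem}

Put $\ell=\sqrt T$. For a Schwartz function $\psi$ define
\[
H_\psi=\ell^{-3/2}\sum_{j\in\Z}\psi(j/\ell)(x_j-a_Nj),\qquad F_\psi=\ell^{-1/2}\sum_{j\in\Z}\psi(j/\ell)(\eta_j-a_N).
\]

\begin{lem}\label{Lfile}
Under the assumptions of Theorem \ref{main}, for $\psi\in C_c^\infty(\R)$ and test functions $u(\omega)$,
\[
\Big|T\cE(H_\psi,u)-\frac1{2\chi}\E[F_{\psi'}u]\Big|\le o(1)\big(T\cE(u)+\|u\|^2\big)^{1/2}.
\]
\end{lem}

In the last two lemmas $\delta\downarrow0$ and $N\to\infty$.

\begin{lem}\label{Lneck}
There is a continuous function $r$ of $Z$, with bounded gradient for each $\delta$, that has the following properties.

(a) The difference $r-n$ is a function of $\hat\omega$, bounded by $1$, which vanishes with probability $1-o(1)$. When the tagged ball is level with another ball, $r\in\Z+\frac12$. At each point $\nabla r$ involves at most two balls, and $\cE(r)=(1+o(1))\nu$.

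(b) For each $\varepsilon>0$ there is a bounded function $G(\hat\omega)$ such that $\||\nabla r|^2-G\|_1\le\varepsilon\nu$ and, for test functions $u(\hat\omega)$,
\[
|\Cov(G,u)|\le C_\varepsilon\sqrt{\nu\cE(u)}+\varepsilon\nu\|u\| .
\]

(c) Let $\phi$ be $Q$-periodic on $\Z$ and linear between integers. Put $\Delta\phi(j)=\phi(j+1)-2\phi(j)+\phi(j-1)$. For test functions $u(\hat\omega,n\bmod Q)$,
\[
\big|\cE(\phi(r),u)+\nu\E[\Delta\phi(n)u]\big|\le o(1)\big(\sqrt{\nu\cE(u)}+\nu\|u\|\big).
\]
\end{lem}

\begin{lem}\label{Lharm}
For test functions $u(\hat\omega)$ we have $|\cE(r,u)|\le o(1)\sqrt{\nu\cE(u)}$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
By passing to subsequences, we may assume that $\alpha$ exists, and that either $\delta\le0$ throughout or $\delta>0$ throughout. In the first case $X_t=x_0(t)$, and we put $r=0$.

\emph{Step 1: moment bounds.} Apply Lemma \ref{Lmart}(a) to $k^{-1}(x_0+\dots+x_{k-1})$, whose gradient has length $k^{-1/2}$. Compare this average with $x_0$ by Lemma \ref{Lstat}(d), and take $k=\lceil\sqrt t\,\rceil$. For $t\le T$ we get
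\begin{equation}\label{mom}
\|x_0(s+t)-x_0(s)\|_q\le C_q\big(\sqrt{t/k}+\sqrt{k-1}\big)\le C_qt^{1/4}.
\end{equation}
Hence $T^{-1/4}x_0(T\cdot)$ is tight in $C[0,1]$ and has bounded moments of all orders. Lemma \ref{Lmart}(a) and Doob's inequality also give, with $r_t=r(Z_t)$,
\begin{equation}\label{mom2}
\big\|\sup_{s\le t}|X_s|\big\|_q\le C_q\sqrt t,\qquad\big\|\sup_{s\le t}|r_s-r_0|\big\|\le C\sqrt{\nu t}.
\end{equation}

\emph{Step 2: the file.} For $t\le1$ write $H_\psi(t)=H_\psi(Z_{Tt})$ and $M_\psi(t)=M^{H_\psi}_{Tt}$. The bracket $\langle M_\psi,M_\varphi\rangle_t$ is deterministic, and it tends to $t\int\psi\varphi$ because $N\gg\ell$. Put $\mathcal A\psi=\psi''/(2\chi)$ and
\[
R_\psi(t)=H_\psi(t)-H_\psi(0)-\int_0^tH_{\mathcal A\psi}(s)\,ds-M_\psi(t).
\]
By \eqref{mom}, Lemma \ref{Lstat}(d) and periodicity,
\[
\|x_j(Tt)-a_Nj\|\le C\ell^{1/2}(1+|j|/\ell).
\]
So $\|R_\psi(t)\|$ is bounded by a fixed Schwartz seminorm of $\psi$, and summation by parts gives $F_{\psi'}=-H_{\psi''}+o(1)$ in $L^2$. Lemmas \ref{Lfile} and \ref{Lmart}(b) now show that $\|R_\psi(t)\|\to0$ for $\psi\in C_c^\infty$. By density this holds for every Schwartz function.

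Let $\psi_s=e^{(t-s)\mathcal A}\psi$. It\^o's formula for the semimartingale $H_{\psi_s}(s)-R_{\psi_s}(s)$ gives
\begin{equation}\label{duh}
H_\psi(t)=H_{\psi_0}(0)+\int_0^tM_{\psi_s}(ds)+R_\psi(t)+\int_0^tR_{\mathcal A\psi_s}(s)\,ds .
\end{equation}
The last two terms tend to $0$. The stochastic integral is Gaussian and independent of $Z_0$, and the first term converges by Lemma \ref{Lstat}(d). So the variables $H_\psi(t)$ converge jointly to $\int\psi\,\mathfrak h(t,\cdot)$, where
\[
\partial_t\mathfrak h=\mathcal A\mathfrak h+\text{space-time white noise},
\]
and $\mathfrak h(0,\cdot)/\sqrt\chi$ is an independent two-sided Wiener process.

If $\psi$ is a probability density supported in $[-\varepsilon,\varepsilon]$, then Lemma \ref{Lstat}(d) gives $\|H_\psi(t)-T^{-1/4}x_0(Tt)\|\le C\sqrt\varepsilon+o(1)$. Thus $T^{-1/4}x_0(Tt)$ converges to $\mathfrak h(t,0)$. This process is centred Gaussian, and it inherits stationary increments from $x_0$. The noise contributes $\sqrt{\chi t/\pi}$ to its variance, and the initial condition contributes $(\sqrt2-1)\sqrt{\chi t/\pi}$. Therefore $\mathfrak h(\cdot,0)$ has the law of $(2\chi/\pi)^{1/4}B^{1/4}$.

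\emph{Step 3: the rank.} If $\alpha=0$, then $\|\sup_{t\le T}|r_t|\|=o(\Sigma)$ by \eqref{mom2}. Let $\alpha>0$, so that $\nu T\to\infty$. Lemmas \ref{Lharm} and \ref{Lmart}(b) give
\[
\|r_t-r_0-M^r_t\|=o(\sqrt{\nu T}),\qquad t\le T.
\]
Next apply Lemma \ref{Lmart}(b) with $f=0$ and with the function $G-\E G$ from Lemma \ref{Lneck}(b). This gives
\[
\big\|\langle M^r\rangle_t-2\nu t\big\|_1\le C_\varepsilon\sqrt{\nu T}+C\varepsilon\nu T .
\]
So the bracket of $M^r_{Tt}/\sqrt{2\nu T}$ tends to $t$. Since $\nabla r$ involves only two balls, $|\nabla r\cdot\nabla H_\psi|\le C\ell^{-3/2}|\nabla r|$. The mixed brackets with the stochastic integrals in \eqref{duh} are therefore $O(\ell^{-1/2})$ in $L^1$.

By the martingale central limit theorem, $M^r_{Tt}/\sqrt{2\nu T}$ converges to a Wiener process independent of $\mathfrak h$. Lemma \ref{Lmart}(a) shows that $r_{Tt}/\sqrt{2\nu T}$ is tight, so it has the same limit. Its second moment at $t=1$ tends to $1$, so its square is uniformly integrable. For every $\alpha$, both conclusions of the theorem thus hold for $x_0(t)+ar_t$ in place of $X_t$.

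\emph{Step 4: the tagged ball.} Let
\[
Y=\max_{0<|j|\le N}|j|^{-3/4}\,|x_j-x_0-jL/N| .
\]
By Lemma \ref{Lstat}(d), $Y$ and $\sqrt N(L/N-a_N)$ have bounded moments of all orders. By periodicity,
\begin{equation}\label{dec}
|X_t-x_0(t)-an_t|\le Y_t|n_t|^{3/4}+|L/N-a|\,|n_t| .
\end{equation}
We know that $\|n_T\|\le C\Sigma$. An axial interval of length $1$ contains a bounded number of centres, so $|n_T|\le C(1+|X_T-x_0(T)|)$ and $\|n_T\|_4\le C\sqrt T$. By H\"older's inequality, the $L^2$ norm of the right side of \eqref{dec} at $t=T$ is at most
\[
C\Sigma^{3/4}+C\sqrt{T/N}+C|a_N-a|\Sigma=o(\Sigma).
\]
This proves that $\E X_T^2/\Sigma^2\to1$.

By stationarity and the moment bounds, with probability $1-o(1)$ we have $Y_t\le T^{1/20}$ at all integer times $t\le T$, and $X$ oscillates by at most $T^{1/20}$ between consecutive integer times. Since $\Sigma\ge C^{-1}T^{1/4}$, the right side of \eqref{dec} is $o(\Sigma)$ in probability, uniformly over integer $t\le T$. The weak convergence follows.
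\end{proof}

\begin{proof}[Proof of Theorem \ref{hop}]
Let $\phi(j)=e^{i\vartheta j}$ with $\vartheta\in2\pi\mathbb Q$. By Lemma \ref{Lneck}(a,c) and Lemma \ref{Lmart}(b),
\[
\phi(n_{t/\nu})+(2-2\cos\vartheta)\int_0^t\phi(n_{s/\nu})\,ds
\]
is a martingale up to an error that is $o(1)$ in $L^2$, uniformly for bounded $t$. Solving the resulting linear equation, we find that the conditional expectation of $\phi(n_{t/\nu}-n_{s/\nu})$, given the past up to time $s/\nu$, tends to $e^{-(2-2\cos\vartheta)(t-s)}$. The variables $n_{t/\nu}$ are tight by \eqref{mom2}, so the first claim follows.

If $n_{t/\nu}\ne0$ then $T_{\rm hop}\le t/\nu$, so $\nu T_{\rm hop}$ is bounded in probability. On the other hand, $r_0=0$ with probability $1-o(1)$, while $|r|\ge1/2$ at time $T_{\rm hop}$. So \eqref{mom2} gives $\mathbb P(\nu T_{\rm hop}\le t)\le Ct+o(1)$.
\end{proof}

\section{Proof of Lemmata \ref{Lstat} and \ref{Lmart}}

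\begin{proof}[Proof of Lemma \ref{Lstat}]
Increasing a gap preserves admissibility, and no constraint acts across a gap larger than $1$. This gives (a).

Choose $m_0$ so that any $m_0$ admissible centres span an axial length greater than $1$. Admissibility is then a condition on groups of $m_0$ consecutive balls. On each side of the arc in (b), divide the balls into blocks of $m_0$, and integrate out the gaps between adjacent blocks. Only adjacent blocks interact, and they do so through a kernel with values in $[e^{-p}/p,1/p]$.

By Birkhoff's theorem \cite{Bi}, a product of $k$ such kernels equals a kernel of rank one, up to a factor that tends to $1$ exponentially and uniformly. Hence the conditional density of the arc is determined up to a factor $1+O(\theta^k)$, whatever $N$ and the conditioning are. Letting $k\to\infty$ defines $\mu^\delta$ and proves (b). The laws of finitely many balls between two gaps larger than $1$ are continuous in $\delta$. They approximate the marginals of $\mu^\delta$ uniformly, so these are continuous too.

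Part (b) gives the first claim in (c). It also gives $|\Cov(f,f')|\le C\theta^k\|f\|\|f'\|$ for arcs at distance $k$, and the second claim follows by summation.

On each half of the circle, the gaps form a stationary sequence with bounded moments of all orders and uniformly exponential $\varphi$-mixing. Its mean and covariances converge to those under $\mu^{\delta_*}$. The moment bound and the invariance principle in (d) are classical for such sequences \cite{Bil,Do}. Finally, condition on the set of gaps that exceed $1$ and on all other variables. The excesses of these gaps over $1$ are then independent exponential variables, so $\chi\ge e^{-p}p^{-2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lmart}]
Part (a) is the Lyons--Zheng decomposition \cite[Section 5.7]{FOT} for the stationary reversible environment. The process $\hat M$ is $M^f$ evaluated on the reversed path.

Part (b) is the resolvent argument of Kipnis and Varadhan \cite{KV}. Let $v$ be the test function such that
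\[
\cE(v,u)+\E[vu]/T=\cE(f,u)+\E[Gu]\quad\text{for all }u .
\]
Then $\cE(v)+\|v\|^2/T\le\varepsilon^2$. Averaging functions of bounded support over the group shows that $\frac12\Delta(f-v)=G-v/T$ weakly in $O_L$, with Neumann boundary conditions. The expression to be estimated therefore equals
\[
v(Z_t)-v(Z_0)-M^v_t-T^{-1}\int_0^tv(Z_s)\,ds .
\]
Its norm is at most $(2+\sqrt2+1)\varepsilon\sqrt T$.
\end{proof}

\section{Proof of Lemma \ref{Lfile}}

Lemma \ref{Lfile} is a form of the Boltzmann--Gibbs principle; compare \cite{Spo} for smooth potentials. We prove it by writing functions as approximate divergences. The vector fields are first allowed to change $L$, and this is corrected afterwards.

Call a gap a \emph{break} if it exceeds $1$. A \emph{window} is an arc of $m$ sites. If it contains at least two breaks, its \emph{core} consists of the balls between the first and the last break. The core variables are the transversal coordinates of these balls and the gaps between them. Let $\cG$ be generated by the location of the core and by all other variables. When there is no core, $\cG$ contains all variables.

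Given $\cG$, a core of $k$ balls has a law $\pi_k$ with density proportional to $e^{-p\sum\eta_j}$ on the open set $A_k^\delta$ of admissible ordered configurations. This set is connected, because all gaps can be increased beyond $1$, and the configurations so obtained form a convex set.

If $f$ depends on an arc inside the window, at distance $k$ from its ends, then for some $\theta_1<1$
\begin{equation}\label{cond}
\|\E[f|\cG]-\E f\|\le C\theta_1^k\|f\|_4 .
\end{equation}
Indeed, by Lemma \ref{Lstat}(a) there is a break within $k/2$ sites of each end, except on an event of exponentially small probability. When these breaks exist, Lemma \ref{Lstat}(b) applies.

A \emph{window field} $w$ is a vector field in the core variables that depends only on the window and, given $\cG$, is of class $H^1$ with compact support in $A_k^\delta$. It vanishes when there is no core. Let $\bar w$ be the sum of its $\eta$-components. Let $\dv w$ be its divergence with respect to $\mu_N$, that is, the ordinary divergence minus $p\bar w$.

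\begin{lem}\label{Lwin}
Fix $m$ and $\varepsilon>0$. For every function $f$ of the window there is a window field $w$ with
\[
\|\dv w-f+\E[f|\cG]\|\le\varepsilon\|f\|_4,\qquad\|w\|\le C_{m,\varepsilon}\|f\|_4 .
\]
\end{lem}

\begin{proof}
For each $k\le m$ choose a connected Lipschitz domain $D_k$, relatively compact in $A_k^{\delta_*}$, whose complement has small $\pi_k$-measure. These properties persist for $\delta$ near $\delta_*$. Given $\cG$, put $f_1=1_{D_k}(f-\pi_k(f|D_k))$. By H\"older's inequality,
\[
\|f_1-f+\E[f|\cG]\|\le C\max_k\pi_k(D_k^c)^{1/4}\|f\|_4 .
\]
On a bounded Lipschitz domain the ordinary divergence has a bounded linear right inverse, from the functions in $L^2$ with integral zero to $H^1_0$ (Bogovskii; see \cite[Section III.3]{Ga}). Apply it to $f_1$ times the density of $\pi_k$, and divide the result by that density.
\end{proof}

Now let $w$ be a sum of window fields whose windows lie in one arc. Take a second arc $B$ of $m'$ sites, at distance $k_0+1$ to the right of the first. Fix $h\in C_c^\infty(1,\infty)$, $h\ge0$, and multiply it by a bounded factor so that $\E h(\eta_0)=1$. Put
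\[
A=\frac1{m'}\sum_{j\in B}h(\eta_j),\qquad\tilde w=\frac1{m'}\sum_{j\in B}h(\eta_j)\big(w-\bar w\,\partial_{\eta_j}\big).
\]
The field $\tilde w$ preserves $L$. It is therefore induced by velocities $V$ of the balls, which vanish to the left and to the right of the two arcs. The axial velocity of ball $j$ is the sum of the $\eta$-components of $\tilde w$ to its left.

When $\eta_j>1$, this gap enters no constraint. So, with the remaining variables fixed, each term of $\tilde w$ has compact support in $A_k^\delta\times(1,\infty)$. Integration by parts on the level sets of $L$ gives
\begin{equation}\label{ibp}
\E[u\dv\tilde w]=-\E[V\cdot\nabla u].
\end{equation}
This uses the weak gradient of $u$ only on the set where all gaps are positive. Furthermore,
\[
\dv\tilde w=A\dv w-\frac{\bar w}{m'}\sum_{j\in B}(h'-ph)(\eta_j),\qquad\E(h'-ph)(\eta_0)=0 .
\]
Lemma \ref{Lstat}(c) then gives
\begin{equation}\label{comp}
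\|\dv\tilde w-\dv w\|\le C(m')^{-1/2}\big(\|\dv w\|+\|\bar w\|\big).
\end{equation}
We record one consequence for Section 5.

\begin{lem}\label{Leq}
Fix an arc and $\varepsilon>0$. Let $f$ be a bounded function of that arc. Let $u\in L^2(\mu_N)$ be weakly differentiable where all gaps are positive. Then
\[
|\Cov(f,u)|\le\|f\|_\infty\big(\varepsilon\|u\|+C_\varepsilon\sqrt{\cE(u)}\big).
\]
\end{lem}

\begin{proof}
Place the arc in the middle of a large window and use \eqref{cond} and Lemma \ref{Lwin}. Then take $m'$ large in \eqref{comp}. This gives $\|f-\E f-\dv\tilde w\|\le\varepsilon\|f\|_\infty$ and $\|V\|\le C_\varepsilon\|f\|_\infty$. Now apply \eqref{ibp}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lfile}]
Fix a large $m$. Constants without the subscript $m$ will not depend on it. Let $\Gamma=\sum_{j=0}^{m-1}(\eta_j-a_N)$, so that $\|\Gamma\|^2=m\chi+O(1)$. Summing \eqref{cond} over the window gives $\|\E[\Gamma|\cG]\|\le C$. By Lemma \ref{Lwin} there is a window field $w_0$ with
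\[
\|\dv w_0+\Gamma\|\le C,\qquad\|w_0\|\le C_m .
\]
Integration by parts in the core variables gives
\[
\E\bar w_0=-\E[\Gamma\dv w_0]=m\chi+O(\sqrt m).
\]

Let $w_b$ be the shift of $w_0$ by $bm$ sites, and put
\[
w=\sum_{b\in\Z}\kappa_bw_b,\qquad\kappa_b=\frac{\psi((b+1)m/\ell)-\psi(bm/\ell)}{\E\bar w_0}.
\]
Only $O(\ell/m)$ coefficients are nonzero, and
\[
\kappa_b=\frac{\psi'(bm/\ell)}{\chi\ell}\big(1+O(m^{-1/2})\big)+O_m(\ell^{-2}).
\]
Form $\tilde w$ with $m'=\lceil\ell\rceil$. The two arcs fit on the circle because $N\gg\ell$. Since $\sum\kappa_b=0$, we have $\E\bar w=0$, and hence $\|\bar w\|\le C_m\ell^{-1/2}$ by Lemma \ref{Lstat}(c). The same lemma and \eqref{comp} give
\begin{equation}\label{dvw}
\|\dv\tilde w+\chi^{-1}\ell^{-1/2}F_{\psi'}\|\le C(m\ell)^{-1/2}+C_m\ell^{-1}.
\end{equation}

By telescoping, the sum of the $\eta$-components of $w$ to the left of ball $j$ has mean $\psi(j/\ell)+O_m(\ell^{-1})$. Its variance is $O_m(\ell^{-1})$. So the axial velocity of ball $j$ differs from $\psi(j/\ell)$ by $O_m(\ell^{-1/2})$ in $L^2$. Its transversal velocity is $O_m(\ell^{-1})$ in $L^2$. Only $O(\ell)$ balls are involved, so
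\begin{equation}\label{vel}
\|V-\ell^{3/2}\nabla H_\psi\|\le C_m .
\end{equation}
Inserting \eqref{dvw} and \eqref{vel} in \eqref{ibp}, we obtain
\[
\Big|T\cE(H_\psi,u)-\frac1{2\chi}\E[F_{\psi'}u]\Big|\le\big(Cm^{-1/2}+C_m\ell^{-1/2}\big)\big(T\cE(u)+\|u\|^2\big)^{1/2}.
\]
Let $\ell\to\infty$ and then $m\to\infty$.
\end{proof}

\section{Proof of Lemmata \ref{Lneck} and \ref{Lharm}}

We first foliate the passage by curves along which the overtaking problem separates.

Three points of $K$ cannot have all mutual distances above $0.96$. Hence no three centres lie in an axial interval of length $1/5$. So at most one centre $(x',y')$, the \emph{partner}, is at axial distance less than $1/10$ from the tagged centre $(x,y)$. The \emph{passage} is the set of $\hat\omega$ that have a partner.

We describe such a configuration by $s=x-x'$, $y$, $y'$ and the \emph{rest}, which consists of the other $N-2$ balls seen from $\bar x=(x+x')/2$. By \eqref{mu}, on admissible configurations,
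\begin{equation}\label{rest}
d\mu_N=d\mu^\circ\,ds\,dy\,dy',\qquad d\mu^\circ=\frac{\Xi_{N-2}}{\Xi_N}\,d\mu_{N-2}\,1_{\{x_0<\bar x<x_1\}}\,d\bar x .
\end{equation}
Inserting one ball in a gap shows that $\Xi_N/\Xi_{N-1}=\E_{\mu_{N-1}}V_1$. By Lemma \ref{Lstat}, this tends to $\E_{\mu^0}V_1$.

Let $e=(y-y')/|y-y'|$, and let $c$ be the common projection of $y$ and $y'$ on $e^\perp$. Put
\begin{gather*}
\lambda^2=2\delta+\delta^2,\qquad\rho=\sqrt{(1+\delta)^2/4-|c|^2},\\
\Lambda=2\rho-\sqrt{1-s^2}=\frac{\lambda^2+s^2-4|c|^2}{2\rho+\sqrt{1-s^2}} .
\end{gather*}
The pair is admissible exactly when $\Lambda>0$ and
\[
y=c+(\rho-\Lambda b_1)e,\qquad y'=c-(\rho-\Lambda b_2)e,\qquad b_1,b_2>0,\quad b_1+b_2<1 .
\]
In these variables $dy\,dy'=|y-y'|^{d-2}\Lambda^2\,de\,dc\,db$. On $\{\Lambda>0\}$ we use oblate spheroidal coordinates:
\[
s/\sqrt2=\lambda\xi\sqrt{1-|v|^2},\qquad\sqrt2\,c=\lambda\sqrt{1+\xi^2}\;v,
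\]
where $\xi\in\R$, $v\in e^\perp$ and $|v|^2<1/2$. Their advantage is the factorization
\[
\lambda^2+s^2-4|c|^2=\lambda^2(1+2\xi^2)(1-2|v|^2).
\]
In the plane $(s/\sqrt2,\sqrt2|c|)$ the coordinates $\xi$ and $|v|$ are orthogonal. Their squared scale factors are
\[
\sigma^2=\lambda^2\,\frac{1+\xi^2-|v|^2}{1+\xi^2}\qquad\text{and}\qquad\sigma^2\,\frac{1+\xi^2}{1-|v|^2}.
\]
Consequently
\[
ds\,dc=(\lambda/\sqrt2)^{d-3}\sigma^2(1+\xi^2)^{(d-2)/2}(1-|v|^2)^{-1/2}\,d\xi\,dv .
\]
For $d=2$ this holds with $c=v=0$.

Each \emph{label} $\gamma=(\text{rest},e,v,b)$ defines a curve with parameter $\xi$, along which only the pair moves. Let $\dot z$ be its velocity. On the labels we put the measure
\[
d\Pi=\frac2{Ig}\,\frac{(1-2|v|^2)^2}{\sqrt{1-|v|^2}}\;d\mu^\circ\,de\,dv\,db .
\]

Let $\kappa\ge\sqrt\delta$ be small, and let $|\xi|\le\kappa/\lambda$. Then $s$ and $c$ are $O(\kappa)$, and so are the gradients of $\rho$ and $\Lambda$ in $(s,c)$. Hence $|\dot z|=(1+O(\kappa))\sigma$. As functions of the two centres, $s/\sqrt2$ and $\sqrt2|c|$ have orthogonal gradients of lengths $1$ and $1+O(\kappa)$, because $(y+y')\cdot e=O(\kappa^2)$. Collecting these formulas, we obtain on admissible configurations
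\begin{equation}\label{key}
\begin{gathered}
d\mu_N=(1+O(\kappa))\,2\nu J\,\Phi(\xi)\,|\dot z|^2\,d\xi\,d\Pi,\\
|\dot z|^2\asymp\delta,\qquad|\nabla\xi|\,|\dot z|=1+O(\kappa).
\end{gathered}
\end{equation}
For $|\xi|\le R:=\delta^{-1/4}$, the errors $O(\kappa)$ can be replaced by $o(1)$.

From now on $\kappa$ is fixed, and $\varepsilon_\kappa$ denotes any quantity with $\lim_{\kappa\to0}\limsup|\varepsilon_\kappa|=0$. For $|\xi|\le\kappa/\lambda$ the two centres stay within $2\kappa$ of the points $(\bar x,\pm e/2)$. Call a label \emph{free} if the rest is at distance more than $1+2\kappa$ from these two points. Its curve is then admissible on this whole range. Conversely, if a curve is admissible somewhere on the range, the distance exceeds $1-2\kappa$. By \eqref{rest}, Lemma \ref{Lstat} and the definition of $g$,
\begin{equation}\label{free}
\Pi(\text{free})=1+\varepsilon_\kappa,\qquad\Pi(\text{admissible somewhere, not free})=\varepsilon_\kappa .
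\end{equation}

Let $\osc_\gamma u$ be the oscillation of $u$ on the curve $\gamma$ over $|\xi|\le\kappa/\lambda$. The Cauchy--Schwarz inequality gives $(\osc_\gamma u)^2\le J\int\Phi|\dot z|^2|\nabla u|^2d\xi$. So, by \eqref{key},
\begin{equation}\label{osc}
\nu\int_{\rm free}(\osc_\gamma u)^2\,d\Pi\le(1+O(\kappa))\,\cE(u).
\end{equation}

Finally, let $\Pi^\pm$ be the measure on configurations obtained from $\Pi$, restricted to free labels, by choosing $\pm\lambda\xi$ uniformly in $[\kappa/2,\kappa]$. On this range $\Phi\asymp_\kappa\delta^{-(d+2)/2}$. So \eqref{key} shows that $\Pi^\pm$ has a density bounded by $C_\kappa$ with respect to $\mu_N$. The density depends on a fixed arc, so Lemma \ref{Leq} applies to it.

\begin{proof}[Proof of Lemma \ref{Lneck}]
Let $\Theta$ equal $0$ on $(-\infty,-R]$ and $1$ on $[R,\infty)$, with $\Theta'$ proportional to $1/\Phi$ in between. Thus $\Theta'=(1+o(1))/(J\Phi)$ there. Put $r=n+\Theta(\xi)-1_{\{\xi>0\}}$ in the passage, and $r=n$ elsewhere. The jump of $n$ at $\xi=0$ is cancelled, and $\Theta(0)=1/2$. By \eqref{key},
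\begin{equation}\label{energy}
|\nabla r|^2\,d\mu_N=(1+o(1))\,2\nu\,\frac{d\xi}{J\Phi(\xi)}\,d\Pi,\qquad|\xi|<R .
\end{equation}
Together with \eqref{free}, this proves (a).

For (b), let $G$ equal $|\nabla r|^2$ on free curves and $0$ elsewhere. Then $\||\nabla r|^2-G\|_1=\varepsilon_\kappa\nu$. In $\E[Gu]$, replace $u$ on each curve by its average over $\lambda\xi\in[\kappa/2,\kappa]$. By \eqref{energy} and \eqref{osc}, the error is at most $C\sqrt{\nu\cE(u)}$. The result has the form $\nu\E[fu]$, where $f$ depends on a fixed arc, $0\le f\le C_\kappa$ and $\nu\E f=\E G$. Choosing $\kappa$ small and applying Lemma \ref{Leq} gives (b).

For (c), let $u_j$ be the restriction of $u$ to $\{n=j\}$. In the passage from rank $j$ to rank $j+1$ we have $\nabla\phi(r)=(\phi(j+1)-\phi(j))\nabla r$. Since $\nabla\xi\cdot\dot z=1$, it follows from \eqref{key} that
\[
\big|\nabla\xi-\dot z/|\dot z|^2\big|=o(|\nabla\xi|),\qquad|\xi|<R .
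\]
By \eqref{key}, \eqref{free} and the Cauchy--Schwarz inequality, in this passage
\[
\frac12\int\nabla r\cdot\nabla u\,d\mu_N=\nu\int_{\rm free}\big(u(\gamma,R)-u(\gamma,-R)\big)\,d\Pi+\varepsilon_\kappa\sqrt{\nu\cE(u)} .
\]
Because $\int_R^\infty d\xi/\Phi\to0$, the argument for \eqref{osc} lets us replace the integral on the right by $\int u_{j+1}\,d\Pi^+-\int u_j\,d\Pi^-$, with an error term of the same form. By Lemma \ref{Leq}, this difference equals
\[
\E u_{j+1}-\E u_j+\varepsilon_\kappa\|u\|+O_\kappa\big(\sqrt{\cE(u)}\big).
\]
Sum by parts over $j\in\Z/Q$ and let $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lharm}]
We have $\cE(r,u)^2/\cE(u)=\cE(r)-\min_t\cE(r+tu)$. So it suffices to show that
\[
\liminf\cE(U)/\nu\ge1
\]
for every sequence of functions $U=r+u$. We may assume that $\cE(U)\le\nu$. Write $U=n+U_0(\hat\omega)$ and put
\[
\zeta=1+U_0\circ S-U_0 .
\]
This is the change of $U$ when the tag is handed to the next ball. Where all gaps are positive, $\zeta$ is weakly differentiable and $\cE(\zeta)\le4\nu$. We show that a truncation of $\zeta$ has mean nearly $1$ at the entrance of the passage. The difficulty is that we have no uniform bound on $\|\zeta\|$. Its mean could be carried by rare jammed configurations.

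\emph{Step 1: the passage controls $\zeta$.} Let $\gamma^*$ be the label obtained from $\gamma$ by reversing $e$ and exchanging $b_1$ and $b_2$. This involution preserves $\Pi$ and the set of free labels. Handing the tag to the partner turns $(\gamma,-\xi)$ into $(\gamma^*,\xi)$. Hence, for $\xi>0$,
\[
\zeta(\gamma,-\xi)=U(\gamma^*,\xi)-U(\gamma,-\xi).
\]
Put $\zeta^*(\gamma,-\xi)=\zeta(\gamma^*,-\xi)$. Then $|\zeta+\zeta^*|\le\osc_\gamma U+\osc_{\gamma^*}U$, and \eqref{osc} gives
\begin{equation}\label{low}
\int\Big(\frac{\zeta+\zeta^*}2\Big)^2d\Pi^-\le(1+O(\kappa))\,\frac{\cE(U)}\nu .
\end{equation}

\emph{Step 2: isolated pairs.} Let $\mathcal I$ be the event that $\eta_0<4$ and that all balls other than $0$ and $1$ are at axial distance more than $3$ from the midpoint of these two. Given the rest, the pair is uniformly distributed on the admissible part of $(0,4)\times K^2$.

This set satisfies a Poincar\'e inequality uniformly in $\delta$. Indeed, the part where $\eta_0>2$ is convex, and the other part is carried into it along admissible segments by $\eta_0\mapsto\eta_0+2$. Writing $\langle f\rangle$ for the mean of $f$ given the rest, we have
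\begin{equation}\label{poin}
\E[(f-\langle f\rangle)^2;\mathcal I]\le C\cE(f).
\end{equation}
The rests that occur in $\mathcal I$ are free for every $e$. On them, both $\mu_N|_{\mathcal I}$ and $\Pi^-$ have marginals comparable to $\mu^\circ$. Write
\[
2\langle\zeta\rangle=(\zeta+\zeta^*)-(\zeta-\langle\zeta\rangle)-(\zeta^*-\langle\zeta\rangle),
\]
and integrate the square over $\mathcal I$ with respect to $\Pi^-$. By \eqref{low} and \eqref{poin},
\begin{equation}\label{L2}
\E[\zeta^2;\mathcal I]\le C_\kappa .
\end{equation}

\emph{Step 3: the mean of $\zeta$ on isolated pairs.} We let the tagged ball carry a hole through the file. Paths of a related kind give the lower bounds on self-diffusion in \cite{Spo91,Os}.

Draw $N-1$ balls $(x_j,y_j)$ from $\mu_{N-1}$, and increase the period by $10$ at ball $0$. That is, leave the balls $-1,-2,\dots$ in place, and move the balls $1,2,\dots$ to the right by $10$, repeating this periodically. Ball $0$ can now be put anywhere in $[x_0,x_0+10]$, since none of its axial distances from the other balls is smaller than before.

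Insert the tagged ball, with transversal coordinate uniform in $K$. Let $\beta_1,\beta_3$ be uniform in $(3,4)$ and $\beta_2$ uniform in $(6,7)$, all independent. We define four configurations by the axial positions of the tagged ball and of ball $0$:
\begin{align*}
P_1&=(x_{-1}+\beta_1,\ x_0+10),&P_2&=(x_0+\beta_1,\ x_0+\beta_2),\\
P_3&=(x_0+\beta_2,\ x_0+\beta_1),&P_4&=(x_0+\beta_3,\ x_0).
\end{align*}
On the segments $P_1P_2$ and $P_3P_4$, the tagged ball stays at axial distance more than $2$ from all others. So both segments are admissible, and the rank is constant on each.

At each time along these segments, the law of $\hat\omega$ has density at most $2|K|^{-1}e^{10p}\,\Xi_N/\Xi_{N-1}\le C$ with respect to $\mu_N$. To see this, condition on the variable $\beta_i$ that moves ball $0$. The gaps between untagged balls are then translates of the original gaps. Given these, the axial position of the tagged ball has density at most $2$. The speed along the segments is bounded in $L^2$. Integrating $\nabla U$ along them gives
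\[
|\E U_0(P_2)-\E U_0(P_1)|+|\E U_0(P_4)-\E U_0(P_3)|\le C\sqrt\nu .
\]

Seen from the tagged ball, $P_1$ and $P_4$ have the same law, because $\mu_{N-1}$ is shift invariant. Moreover, $P_2$ and $S^{-1}P_3$ lie in $\mathcal I$, have the same rest, and have bounded densities. So \eqref{poin}, applied to $U_0\circ S$, gives $\E|U_0(P_3)-U_0(SP_2)|\le C\sqrt\nu$. Let $f$ be the density of $P_2$. We have shown that
\begin{equation}\label{mean}
\E[f\zeta]=1+O(\sqrt\nu).
\end{equation}
The function $f$ is bounded and supported in $\mathcal I$. It depends on a fixed arc, because closing the hole affects only the constraints near it.

\emph{Step 4: conclusion.} Let $\zeta_k$ be $\zeta$ truncated at $\pm k$. By \eqref{L2} and \eqref{mean},
\[
\E[f\zeta_k]\ge1-C_\kappa/k-o(1).
\]
Since $\|\zeta_k\|\le k$ and $\cE(\zeta_k)\to0$, Lemma \ref{Leq} gives
\[
\E[f\zeta_k]=\E\zeta_k+o(1),\qquad\int\zeta_k\,d\Pi^-=\Pi(\text{free})\,\E\zeta_k+o(1).
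\]
Truncation is an odd contraction, so $|\zeta_k+\zeta_k^*|\le|\zeta+\zeta^*|$. The Cauchy--Schwarz inequality now yields, for large $k$,
\[
\int\Big(\frac{\zeta+\zeta^*}2\Big)^2d\Pi^-\ge\Pi(\text{free})\big(1-C_\kappa/k-o(1)\big)^2 .
\]
Combine this with \eqref{low} and \eqref{free}. Pass to the limit along the sequence, then let $k\to\infty$, and finally let $\kappa\to0$. This gives $\liminf\cE(U)/\nu\ge1$.
\end{proof}

\end{document}
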